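\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for the Yang-Mills heat flow]{Soliton resolution and a large data scaling law\\ for the Yang-Mills heat flow on $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary finite energy solutions of the Yang-Mills heat flow on $\R^4$, for any compact structure group and with no symmetry or smallness assumption. Every solution resolves, continuously in time, into finitely many decoupled Yang-Mills connections. Their scales and positions are bounded by a multiple of $\exp\big(K\int_{1\le |x|\le\sqrt t}|F_0|\,|x|^{-2}dx\big)$, where $F_0$ is the initial curvature. The equivariant solutions of Sire, Wei, Zheng and Zhou attain this bound up to the value of $K$. When the integral converges, all limits of the energy density have the same mass, barycenter and moment of inertia. This excludes blow-down and unbounded oscillation of the outer scale at every energy level.
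\end{abstract}

\maketitle

\section{Introduction}

{\bf The Yang-Mills heat flow on $\R^4$.} Let $G$ be a compact Lie group, with an invariant inner product on its Lie algebra. A connection $A$ on $\R^4\times G$ has curvature $F_A=dA+A\wedge A$ and energy $E(A)=\int_{\R^4}|F_A|^2dx$. The gradient flow of $E/2$ is
\begin{equation}\label{YM}
\pp_tA=-D_A^*F_A .
\end{equation}
By a \emph{finite energy solution} we mean a smooth solution of \eqref{YM} on $\R^4\times[0,\infty)$ with $\sup_tE(A(t))<\infty$. Waldron \cite{W1} proved that bounded energy prevents singularities in finite time, so the question that remains is what happens as $t\to\infty$. As in \cite{DW}, we take the solution as given. Its energy is nonincreasing, and we write
$$
F(t)=F_{A(t)},\qquad F_0=F(0),\qquad E_0=E(A(0)),\qquad E_\infty=\lim_{t\to\infty}E(A(t)).
$$

{\bf Bubbles.} A \emph{bubble} is a smooth, non-flat, finite energy solution $Q$ of $D_Q^*F_Q=0$ on $\R^4$. Instantons and anti-instantons of every charge are bubbles, and so are the non-minimal connections of Sibner, Sibner and Uhlenbeck \cite{SSU}. No classification of bubbles is known. Each has energy at least a constant $\eps_0>0$ depending only on $G$, which we fix in Lemma \ref{reg}. The \emph{scale} of $Q$ is $\|F_Q\|_{L^\infty}^{-1/2}$, and a \emph{center} of $Q$ is a point where $|F_Q|$ is maximal.

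{\bf Earlier work on the long time behavior.} On closed four-manifolds, bubbling along sequences of times was analyzed in \cite{Struwe,Schlatter,HS}, and Uhlenbeck compactness along arbitrary sequences is proved in \cite{W2}. On $\R^4$, Oh and Tataru \cite{OT} showed that a topologically trivial solution either converges to a flat connection or bubbles. They also showed that it converges if its energy is below twice that of the ground state. For $G=SU(n)$, Dayaprema and Waldron \cite{DW} proved convergence to an instanton when $\|F_0^+\|_{L^2}^2<8\pi^2$ and $F_0^+\in L^p$ for some $1<p<2$. Solutions that blow up in infinite time are constructed in \cite{SWZ}.

Our starting point is the paper of Sire, Wei, Zheng and Zhou \cite{SWZZ}, which follows the work of Gustafson, Nakanishi and Tsai \cite{GNT} on harmonic maps. They construct $SO(4)$-equivariant solutions close to one instanton. The scale $\la(t)$ is driven by a slowly decaying tail $\Theta_0$ of the data, according to
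\begin{equation}\label{SWZZlaw}
\log\la(t)\approx-\frac32\int^{\sqrt t}s\,\Theta_0(s)\,ds .
\end{equation}
The scale can therefore tend to zero, tend to infinity, or oscillate between the two.

For related critical heat flows, decompositions into bubbles that hold for all large times are due to Jendrej and Lawrie \cite{JL}, Jendrej, Lawrie and Schlag \cite{JLS}, and Aryan \cite{Aryan}. Under symmetry, the scales have been classified by Kim and Merle \cite{KM}. The borderline models closest to \eqref{YM} were treated recently by Jeong and Kim \cite{JK}.

{\bf Results: resolution into bubbles and the scaling law for arbitrary data.} We first show that every solution of \eqref{YM} is asymptotically a superposition of bubbles.

\begin{theorem}\label{thm1}
Let $A$ be a finite energy solution. For each $t$ there exist
\begin{itemize}
\item an integer $0\le J(t)\le E_0/\eps_0$ and bubbles $Q_1(t),\dots,Q_{J(t)}(t)$, with scales $\la_j(t)$ and centers $x_j(t)$,
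\item disjoint compact sets $\Omega_j(t)$ and gauge transformations $u_j(t)$ defined near $\Omega_j(t)$,
\end{itemize}
such that, as $t\to\infty$,
\begin{equation}\label{res}
\|F_A\|_{L^2(\R^4\setminus\bigcup\Omega_j)}+\sum_{j}\Big(\|u_j(A)-Q_j\|_{L^4(\Omega_j)}+\|F_{u_j(A)}-F_{Q_j}\|_{L^2(\Omega_j)}+\|F_{Q_j}\|_{L^2(\R^4\setminus\Omega_j)}\Big)\to0
\end{equation}
and
\begin{equation}\label{decouple}
\min_{i\ne j}\Big(\frac{\la_i}{\la_j}+\frac{\la_j}{\la_i}+\frac{|x_i-x_j|}{\la_i}\Big)\to\infty .
\end{equation}
In particular $\sum_jE(Q_j(t))\to E_\infty$. Every sequence $t_n\to\infty$ has a subsequence along which one can take $J$ constant and each $Q_j$ a translated and rescaled copy of a fixed bubble.
\end{theorem}

The next theorem bounds the whole configuration in terms of the initial data. It is the form that \eqref{SWZZlaw} takes for general solutions.

\begin{theorem}\label{thm2}
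There is a constant $K$, depending only on $G$, with the following property. Let $A$ be a finite energy solution and set
\begin{equation}\label{law}
\cR(t)=\exp\Big(K\int_{1\le|x|\le\sqrt t}\frac{|F_0(x)|}{|x|^2}\,dx\Big),\qquad\text{so that}\quad \log\cR(t)=o\big(\sqrt{\log t}\,\big).
\end{equation}
Then there is a constant $C_A$ such that
\begin{equation}\label{conf}
\limsup_{t\to\infty}\int_{|x|\ge M\cR(t)}|F(t)|^2dx\le\frac{C_A}{M^2}\qquad\text{for all }M>0 ,
\end{equation}
and the bubbles of Theorem \ref{thm1} satisfy $\la_j(t)+|x_j(t)|\le C_A\cR(t)$ for large $t$. Moreover, exactly one of the following holds:
\begin{enumerate}
\item $E_\infty=0$ and $\|F(t)\|_{L^\infty}=o(1/t)$;
\item $E_\infty>0$ and $\|F(t)\|_{L^\infty}\ge C_A^{-1}\cR(t)^{-2}\ge\exp\big(-o(\sqrt{\log t}\,)\big)$ for large $t$.
\end{enumerate}
\end{theorem}

When $E_\infty>0$, define the \emph{outer scale} $\Lambda(t)$ as the infimum of the radii of balls outside which $A(t)$ has energy at most $\eps_0/2$. For the solutions of \cite{SWZZ} it is comparable to $\la(t)$. Our last result says that a nonintegrable tail is the only possible cause of blow-down or of unbounded oscillation of $\Lambda$.

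\begin{theorem}\label{thm3}
Let $A$ be a finite energy solution with $E_\infty>0$ and
\begin{equation}\label{summable}
\int_{\R^4}\frac{|F_0(x)|}{1+|x|^2}\,dx<\infty .
\end{equation}
Then the measures $|F(t)|^2dx$ are tight. All their weak limits as $t\to\infty$ have mass $E_\infty$, the same barycenter, and the same finite second moment. Either $\Lambda(t)\to0$, or
$$
0<\liminf_{t\to\infty}\Lambda(t)\le\limsup_{t\to\infty}\Lambda(t)<\infty .
$$
\end{theorem}

\begin{remark}
The order of growth in \eqref{law} cannot be improved. Take $\Theta_0=-r^{-2}(\log r)^{-a}$ for large $r$ in \cite[Theorem 1.1]{SWZZ}, with $\frac12<a<1$. The solution has finite energy, and $|F_0|$ is comparable to $|x|^{-2}(\log|x|)^{-a}$ at infinity. Both $\log\la(t)$ and $\log\cR(t)$ are then comparable to $(\log t)^{1-a}$.
\end{remark}

\begin{remark}
Theorem \ref{thm2} shows that no finite energy solution has $\|F(t)\|_{L^\infty}$ comparable to $t^{-\gamma}$ with $0<\gamma\le1$. Condition \eqref{summable} holds whenever $F_0\in L^p$ for some $1\le p<2$. For such data of any size, no energy escapes to infinity, and the curvature either is $o(1/t)$ or stays bounded away from zero in $L^\infty$.
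\end{remark}

\begin{remark}
We prove no lower bound for the scales, and we do not know whether $\Lambda(t)\to0$ can occur under \eqref{summable}. We also do not claim that $J(t)$ or the shapes of the bubbles stabilize.
\end{remark}

Theorem \ref{thm1} rests on the spectral gap of the Yang-Mills equation on a neck, which goes back to Uhlenbeck \cite{U1} and R\aa de \cite{Rade}. Because of the gap, the energy of a neck at \emph{any} large time is controlled by a square sum of local dissipations. We therefore need neither the collision intervals of \cite{JLS} nor any quantization of the energy of bubbles.

For Theorems \ref{thm2} and \ref{thm3} we test the stress-energy identity against $|x|^2$, cut off near the geometric mean of the inner and outer scales. This device is due to Waldron \cite{W1}, who used it to prevent collapse. We use it to prevent expansion, and in this direction the dissipation has a favorable sign. The difficulty is the flux through the cutoff, which must be estimated without losing any power of $t$, or even a logarithm. The new step is Proposition \ref{flux}. By averaging over many scales, it bounds the flux by a small multiple of the dissipation plus a term linear in the tail of the data.

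Section \ref{sec-lin} collects the energy identities and two linear estimates, which are proved in the appendices. Section \ref{sec-outer} controls the solution away from the bubbles, and Section \ref{sec-law} establishes the scaling law. Theorem \ref{thm1} is proved in Section \ref{sec-inner}, and Theorems \ref{thm2} and \ref{thm3} in Section \ref{sec-end}.

\section{Energy identities and estimates for the linear problems}\label{sec-lin}

We write $\tau=D_A^*F_A$. The constants $C$, and those implicit in $\lesssim$, depend only on $G$. The curvature satisfies $(\pp_t+\nabla^*\nabla)F=F\#F$, and hence
\begin{equation}\label{bochner}
\tfrac12(\pp_t-\Delta)|F|^2\le-|\nabla F|^2+C|F|^3,\qquad (\pp_t-\Delta)|F|\le C|F|^2 .
\end{equation}
Let $S_{ij}$ be the stress-energy tensor. It is trace-free, $|S|\lesssim|F|^2$, and $|\operatorname{div}S|\lesssim|F||\tau|$. For $w(x,t)$ compactly supported in $x$, we have \cite[Section 2]{W1}
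\begin{equation}\label{stress}
\frac d{dt}\int w|F|^2+2\int w|\tau|^2=\int w_t|F|^2+2\int S_{ij}\,\pp_i\pp_jw .
\end{equation}
For $w=\chi(x)^2$, an integration by parts bounds the right side by $C\int|\chi||\nabla\chi||F||\tau|$. Thus
\begin{equation}\label{local}
\frac d{dt}\int\chi^2|F|^2+\int\chi^2|\tau|^2\lesssim\int|\nabla\chi|^2|F|^2 .
\end{equation}
Since the energy is bounded, the time-integrated forms of these estimates extend to bounded $\chi$ with bounded gradient. It follows that the energy is nonincreasing, that $t\mapsto F(t)$ is continuous in $L^2$, and that
$$
d(t)^2:=\int_t^\infty\!\!\int_{\R^4}|\tau|^2\,dx\,ds\to0\qquad\text{as }t\to\infty .
$$
It also follows that, for $0\le\chi\le1$ and $s\le t$,
\begin{equation}\label{twosided}
\Big|\int\chi^2|F(t)|^2-\int\chi^2|F(s)|^2\Big|\le2d(s)^2+C\|\nabla\chi\|_{L^\infty}\sqrt{E_0(t-s)}\;d(s).
\end{equation}

\begin{lemma}\label{reg}
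There is $\eps_0>0$ with the following property. Let $t\ge r^2$ and $P=B_r(x)\times[t-r^2,t]$. Suppose that $\int_{B_r(x)}|F(s)|^2\le\eps_0$ for $t-r^2\le s\le t$. Then for every $k\ge0$,
$$
r^{2+k}|\nabla^kF(x,t)|\le C_k\,r^{-4}\|F\|_{L^1(P)},\qquad r^{3+k}|\nabla^k\tau(x,t)|\le C_k\|\tau\|_{L^2(P)} .
$$
\end{lemma}

This is \cite[Proposition 3.1]{W1}, where the first bound is stated with $r^{-1}\|F\|_{L^2(P)}$. That version bounds $r^2|F|$ on a smaller cylinder, so \eqref{bochner} and the mean value inequality allow us to pass to the $L^1$ norm. Applied to static solutions with $r\to\infty$, the lemma shows that bubbles have energy at least $\eps_0$.

\begin{lemma}\label{far}
For every $\kappa>0$, we have $\displaystyle\lim_{t\to\infty}\,\sup_{0\le s\le t}\int_{|x|\ge\kappa\sqrt t}|F(s)|^2dx=0$.
\end{lemma}

\begin{proof}
Let $\chi$ vanish on $B_{\kappa\sqrt t/2}$ and equal $1$ outside $B_{\kappa\sqrt t}$, with $|\nabla\chi|\lesssim(\kappa\sqrt t)^{-1}$. Fix $t_1$. By \eqref{local}, $\sup_{s\le t_1}\int\chi^2|F(s)|^2\to0$ as $t\to\infty$. For $t_1\le s\le t$, \eqref{twosided} adds at most $2d(t_1)^2+C\kappa^{-1}\sqrt{E_0}\,d(t_1)$. Now let $t_1\to\infty$.
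\end{proof}

The first linear estimate concerns a single connection on a neck. Put
\begin{equation}\label{yg}
y(r)=r^2\|F(r\,\cdot)\|_{L^2(S^3)},\qquad g(r)=r^3\|\tau(r\,\cdot)\|_{L^2(S^3)} .
\end{equation}
Then $\int y^2\frac{dr}r=\int|F|^2dx$ and $\int g^2\frac{dr}r=\int|x|^2|\tau|^2dx$ over any annulus.

\begin{lemma}\label{neck}
There is $\eps_1>0$ with the following property. Let $A$ be a smooth connection on $\{a/2\le|x|\le2b\}$, where $a<b$. Let $V:[a,b]\to[0,\eps_1]$ be continuous, with $|x|^2|F(x)|\le V(r)$ whenever $r/2\le|x|\le2r$. Then
\begin{equation}\label{neck1}
\int_a^by^2\,\frac{dr}r\lesssim y(a)^2+y(b)^2+\int_a^bg^2\,\frac{dr}r .
\end{equation}
If in addition $\int_a^bV\frac{dr}r\le\eps_1$, then
\begin{equation}\label{neck2}
y(r)\lesssim\frac{a^2}{r^2}\,y(a)+\frac{r^2}{b^2}\,y(b)+z(r),\qquad\text{where}\quad\int_a^br^{2\gamma}z^2\,\frac{dr}r\lesssim\int_a^br^{2\gamma}g^2\,\frac{dr}r\quad\text{for }\gamma=0,1 .
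\end{equation}
\end{lemma}

The second estimate is parabolic. It uses the scale invariant amplitude
\begin{equation}\label{amp}
m(r,t)=r^{-2}\int_{r\le|x|\le2r}|F(t)|\,dx+\int_{r\le|x|\le2r}|F(t)|^2dx .
\end{equation}

\begin{lemma}\label{three}
There are $L\ge15$ and $\eps_2>0$ with the following property. Let $r>0$, $t\ge0$ and $0<\mu\le\eps_2$. Suppose that
$$
m(r',s)\le\mu\qquad\text{for }\ r/L\le r'\le Lr,\quad\max(0,t-L^2r^2)\le s\le t .
$$
If $t\le L^2r^2$, suppose also that $m(r',0)\le\mu/L$ for $r/L\le r'\le Lr$. Then $m(r,t)\le\mu/2$.
\end{lemma}

Lemmas \ref{neck} and \ref{three} are proved in Appendices \ref{app-neck} and \ref{app-three}.

\section{The outer problem}\label{sec-outer}

Fix $\eta\in(0,\frac14]$ with $(4L^5)^\eta\le\frac32$. We call a function $\alpha:(0,\infty)\to(0,\infty)$ \emph{slowly varying} if
$$
\frac{\alpha(r)}{\alpha(r')}\le\max\Big(\frac r{r'},\frac{r'}r\Big)^\eta\qquad\text{for all }r,r'>0 .
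$$
Outside the region occupied by the bubbles, the curvature is bounded by a decaying contribution from that region and a contribution from the data.

\begin{proposition}\label{outer}
Let $0<\eps\le\min(1,\eps_2/20)$, and let $R:[0,T]\to(0,\infty)$ be nondecreasing. Suppose that
\begin{equation}\label{hyp}
\int_{|x|\ge R(s)}|F(s)|^2dx\le\eps^2\qquad\text{for }0\le s\le T .
\end{equation}
Let $\alpha$ be slowly varying, with $m(r,0)\le\alpha(r)$ for $r\ge R(0)$. Then for $0\le t\le T$ and $r\ge R(t)$,
$$
m(r,t)\le L\,B(r,t),\qquad B(r,t):=\eps\Big(\frac{R(t)}r\Big)^\eta+\alpha(r+\sqrt t)\Big(\frac r{r+\sqrt t}\Big)^\eta .
$$
\end{proposition}

\begin{proof}
By \eqref{hyp} and the Cauchy-Schwarz inequality, $m\le10\eps$ on the region $\{r\ge R(t),\ 0\le t\le T\}$. For $\vartheta>0$, let $X<\infty$ be the supremum of $m/(B+\vartheta)$ over this region. Fix a point $(r,t)$ in it.

If $r\le LR(t)$, then $m(r,t)\le10\eps\le15B(r,t)$.

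Suppose that $r>LR(t)$, and let $(r',s)$ be as in Lemma \ref{three}. Then $r'\ge R(s)$. Since $\sqrt t\le\sqrt s+Lr$, the numbers $r'+\sqrt s$ and $r+\sqrt t$ differ by a factor of at most $2L^2$. Hence
$$
B(r',s)\le(4L^5)^\eta B(r,t)\le\tfrac32B(r,t).
$$
Put $\mu=\frac32\max(X,L)\,(B(r,t)+\vartheta)$, so that $m(r',s)\le\mu$. If $t\le L^2r^2$, we also have
$$
m(r',0)\le\alpha(r')\le B(r',0)\le\mu/L .
$$
If $\mu\le20\eps$, Lemma \ref{three} gives $m(r,t)\le\mu/2$. If $\mu>20\eps$, the same bound follows from $m\le10\eps$.

We have shown that $X\le\max\big(15,\frac34\max(X,L)\big)$. Therefore $X\le L$, and we let $\vartheta\to0$.
\end{proof}

\section{The global scaling law}\label{sec-law}

We use constants $\eps$ (small), $N$ (large), $K_0$ (large) and $\kappa$ (small). They are chosen in this order and depend only on $G$. Finally we choose a large time $t_0$ depending on the solution. Let $R_0=\kappa\sqrt{t_0}\ge2$ and
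\begin{equation}\label{alpha}
\alpha(r)=C_0\int_{R_0/2}^\infty\min\Big(\frac r{r'},\frac{r'}r\Big)^\eta m(r',0)\,\frac{dr'}{r'}+\kappa^{\eta/2}\min\Big(1,\frac{\sqrt{t_0}}r\Big)^{\eta/4} .
\end{equation}
This function is slowly varying. For $r/2\le a\le r$ we have $m(r,0)\lesssim m(a,0)+m(2a,0)$. Averaging in $a$ shows that $m(r,0)\le\alpha(r)$ for $r\ge R_0$, with a universal $C_0$.

Define $R(t)=R_0$ for $t\le t_0$. For $t\ge t_0$ define
$$
\delta(t)=\alpha(\sqrt t),\qquad R(t)=R_0\exp\Big(K_0\int_{t_0}^t\delta(s)\,\frac{ds}s\Big),\qquad\rho(t)=\Big(\frac{R(t)^2\,t}{\delta(t)}\Big)^{1/4}.
$$
Since $m(r,0)\to0$ as $r\to\infty$, we have $\delta(t)\to0$. For $t_0$ large we also have $\alpha\le2\kappa^{\eta/2}$, so we may assume that $\delta\le\eps$ and $K_0\delta\le\frac14$. Then $R/\sqrt t\le\kappa(t_0/t)^{1/4}$, and the last term of \eqref{alpha} gives $(R/\sqrt t)^{\eta/2}\le\delta$. Consequently, for $t\ge t_0$,
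\begin{equation}\label{params}
\frac R\rho\le\kappa^{1/2},\qquad\Big(\frac R\rho\Big)^\eta\le\delta,\qquad\frac\rho{\sqrt t}\le\kappa^{1/4},\qquad0\le\frac{t\rho'}\rho\le\frac12 .
\end{equation}
The radius $\rho$ is chosen to balance two terms:
\begin{equation}\label{balance}
\frac{tR^4}{\rho^4}=\frac{\delta^2\rho^4}t=\delta R^2 .
\end{equation}

Let $\chi\ge0$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, with $\chi\le1$. Set
$$
w=|x|^2\chi\Big(\frac{|x|}{\rho(t)}\Big),\qquad I(t)=\int w|F(t)|^2dx,\qquad e(t)=\int_{\rho(t)\le|x|\le2\rho(t)}|F(t)|^2dx .
$$
Since $S$ is trace-free, the right side of \eqref{stress} vanishes on $\{|x|\le\rho\}$. On $\{\rho\le|x|\le2\rho\}$ we have $|w_t|+|\nabla^2w|\lesssim1$. Thus
\begin{equation}\label{Iprime}
I'(t)+2\int w|\tau|^2dx\le C_1\,e(t).
\end{equation}

Fix $t\ge4t_0$, and let $R,\delta,\rho$ denote their values at $t$. Let $\zeta(s)$ vanish for $s\le t/4$ and equal $1$ for $s\ge t/2$, with $0\le\zeta'\le8/t$. Define
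$$
\cD(t)=\int_{t/4}^t\zeta^2\!\int_{|x|\le\rho/2}|x|^2|\tau|^2\,dx\,ds,\qquad\Phi(t)=\int_{t/4}^t\zeta^2\!\int_{\rho/16\le|x|\le4\rho}|F|^2\,dx\,ds .
$$
By \eqref{params}, $\rho/2\le\rho(s)\le\rho$ for $t/4\le s\le t$. Multiplying \eqref{Iprime} by $\zeta^2$ and integrating gives
\begin{equation}\label{window}
I(t)+2\cD(t)\le\max_{[t/4,\,t/2]}I+C_1\Phi(t).
\end{equation}

\begin{proposition}\label{flux}
The constants $\eps$ and $N$ can be chosen so that the following holds, with a constant $C_2$ independent of $K_0$, $\kappa$ and $t_0$. If $t\ge4t_0$ and \eqref{hyp} holds on $[0,t]$, then
\begin{equation}\label{fluxest}
C_1\Phi(t)\le\tfrac12\cD(t)+C_2\,\delta(t)R(t)^2 .
\end{equation}
\end{proposition}

\begin{proof}
Take $\eps^2\le\eps_0$. Apply Proposition \ref{outer}, and then Lemma \ref{reg} on balls of radius $|x|/8$. For $16R\le r\le\sqrt t$, $r/2\le|x|\le2r$ and $t/4\le s\le t$, we obtain
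\begin{equation}\label{V}
|x|^2|F(x,s)|\le V(r):=C\Big[\eps\Big(\frac Rr\Big)^\eta+\delta\Big(\frac r{\sqrt t}\Big)^\eta\Big].
\end{equation}
Both $\sup V$ and $\int_{16R}^{\sqrt t}V\frac{dr}r$ are $\lesssim\eps$. We fix $\eps$ so small that \eqref{neck2} applies and that the absorption in Step 2 is possible.

With $y(r,s)$ as in \eqref{yg}, put
$$
Y(r)^2=\int_{t/4}^t\zeta(s)^2y(r,s)^2ds,\qquad Y_*=\sup_{\rho/16\le r\le4\rho}Y(r).
$$
Then $\Phi\lesssim Y_*^2$. Let $\mathcal I=[e^{-N}\rho/16,\,\rho/16]$. For $\kappa$ small, \eqref{params} gives $\mathcal I\subset[16R,\sqrt t]$ and $4\rho\le\sqrt t$.

\medskip\noindent{\bf Step 1: the elliptic estimate.}
Apply \eqref{neck2} at each time $s$, with $a=16R$, $b=\rho/8$ and $y(a)\lesssim1$. Multiply by $\zeta$ and take the $L^2$ norm in $s$. This gives
$$
Y(r)\lesssim\sqrt t\,\frac{R^2}{r^2}+\frac{r^2}{\rho^2}\,Y_*+Z(r),\qquad\int_a^bZ^2\,\frac{dr}r\lesssim\cD .
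$$
By \eqref{balance}, it follows that
\begin{equation}\label{step1}
\int_{\mathcal I}Y^2\,\frac{dr}r\lesssim e^{4N}\delta R^2+Y_*^2+\cD .
\end{equation}
The coefficients of the last two terms do not depend on $N$.

\medskip\noindent{\bf Step 2: the parabolic estimate.}
Let $f(r)=Y(r)/r^2$, which is the norm of $\zeta F(r\,\cdot,\cdot)$ in $L^2(S^3\times[t/4,t])$. Multiply the first inequality in \eqref{bochner} by $\zeta^2$ and integrate over $S^3\times[t/4,t]$. The boundary term at $s=t$ has a good sign. With $\Delta=\pp_r^2+3r^{-1}\pp_r$ and norms taken in the same space, we get
$$
-\tfrac12\Delta(f^2)+\|\zeta\nabla F\|^2\le CVr^{-2}f^2+f\,\|\zeta'F\| .
$$
Here $|f'|\le\|\zeta\nabla F\|$, and $\|\zeta'F\|\lesssim t^{-1/2}Vr^{-2}$ by \eqref{V}. Hence, in the sense of distributions,
$$
-\Delta f\lesssim Vr^{-2}\big(f+t^{-1/2}\big).
$$
Fix $r_1\in\mathcal I$. On $[r_1,\sqrt t]$, the maximum principle and the formula for the radial Newtonian potential give
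$$
f(r)\le\frac{r_1^2}{r^2}f(r_1)+f(\sqrt t)+C\int_{r_1}^{\sqrt t}\min\Big(1,\frac{r'^2}{r^2}\Big)V(r')\big(f(r')+t^{-1/2}\big)\frac{dr'}{r'} .
$$
The integral operator maps each of the functions $1$ and $r^{-2}$ to at most $C\eps$ times itself. Its action on $f$ can therefore be absorbed. By \eqref{V} and \eqref{params},
$$
f(\sqrt t)\lesssim\delta\,t^{-1/2},\qquad\int_{r_1}^{\sqrt t}V\,\frac{dr}r\lesssim\Big(\frac R{r_1}\Big)^\eta+\delta\lesssim e^N\delta .
$$
We conclude that $Y(r)\lesssim Y(r_1)+e^N\delta\,r^2t^{-1/2}$ for $r_1\le r\le\sqrt t$. By \eqref{balance},
\begin{equation}\label{step2}
Y_*^2\lesssim Y(r_1)^2+e^{2N}\delta R^2\qquad\text{for every }r_1\in\mathcal I .
\end{equation}

\medskip\noindent{\bf Step 3: averaging.}
Integrate \eqref{step2} over $\mathcal I$ with respect to $dr_1/r_1$, and use \eqref{step1}:
$$
N\,Y_*^2\lesssim e^{4N}\delta R^2+Y_*^2+\cD .
$$
For $N$ large this implies \eqref{fluxest}.
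\end{proof}

\begin{proposition}\label{confine}
For suitable $K_0$, $\kappa$ and $t_0$, the bound \eqref{hyp} holds for all times. Moreover,
\begin{equation}\label{concl}
I(t)\le\tfrac14\eps^2R(t)^2\quad\text{for }t\ge t_0,\qquad\lim_{t\to\infty}\int_{|x|\ge\rho(t)}|F(t)|^2dx=0 .
\end{equation}
There are also a constant $K$, depending only on $G$, and a constant $C_A$ such that $R(t)\le C_A\cR(t)$, with $\cR$ as in \eqref{law}.
\end{proposition}

\begin{proof}
Let $K_0=16C_2/\eps^2$. By Lemma \ref{far}, as $t_0\to\infty$ we have
$$
\sup_{s\le5t_0}\int_{|x|\ge R_0}|F(s)|^2\to0,\qquad\sup_{t_0\le s\le5t_0}I(s)\le\sup_{s\le5t_0}\int\min(|x|^2,5t_0)\,|F(s)|^2=o(t_0).
$$
So for $t_0$ large, \eqref{hyp} and the bound for $I$ hold strictly up to time $5t_0$. Suppose that both hold up to a time $T\ge5t_0$. We show that both are strict at $T$, which by continuity proves them for all times.

Since $\alpha$ is slowly varying, $\int_{T/2}^T\delta\frac{ds}s\ge\frac12\delta(T)$. Hence $R(T/2)^2\le\big(1-\frac12K_0\delta(T)\big)R(T)^2$. Combining \eqref{window} and \eqref{fluxest}, we find
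$$
I(T)\le\tfrac14\eps^2R(T/2)^2+C_2\delta(T)R(T)^2\le\big(\tfrac14\eps^2-C_2\delta(T)\big)R(T)^2 .
$$
This is the strict bound for $I$.

The energy of $A(T)$ in $\{R\le|x|\le\rho\}$ is at most $I/R^2\le\eps^2/4$. In $\{\rho\le|x|\le\sqrt T\}$ it is $\lesssim\delta(T)^2$, by \eqref{V} and \eqref{params}, and this is at most $\eps^2/4$ for $\kappa$ small. In $\{|x|\ge\sqrt T\}$ it is at most $\eps^2/4$ for $t_0$ large, by Lemma \ref{far}. So \eqref{hyp} is strict at $T$. The last two contributions tend to zero as $T\to\infty$, which gives the limit in \eqref{concl}.

Finally, \eqref{alpha}, \eqref{amp} and Fubini's theorem give
\begin{equation}\label{intdelta}
\int_{t_0}^t\delta(s)\,\frac{ds}s\lesssim1+\int_1^\infty\min\Big(1,\frac{\sqrt t}r\Big)^\eta m(r,0)\,\frac{dr}r\lesssim1+E_0+\int_{1\le|x|\le\sqrt t}\frac{|F_0|}{|x|^2}\,dx .
\end{equation}
This proves the bound for $R(t)$.
\end{proof}

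\section{The inner problem: Proof of Theorem \ref{thm1}}\label{sec-inner}

Let $t_n\to\infty$ be arbitrary, and write $A_n,F_n,\tau_n$ for the values at $t_n$. We pass to subsequences freely. For $n$ large, \eqref{twosided} has the following consequence, uniformly in $x$ and in $r^2\le t_n/2$. If $\int_{B_{2r}(x)}|F_n|^2\le\eps_0/2$, then Lemma \ref{reg} applies on $P=B_r(x)\times[t_n-r^2,t_n]$, and so
\begin{equation}\label{slice}
r^{2+k}|\nabla^kF_n(x)|\le C_k,\qquad r^3|\tau_n(x)|\lesssim\|\tau\|_{L^2(P)}\le d(t_n/2)\to0 .
\end{equation}

\medskip\noindent{\bf Step 1: a maximal family of bubbles.}
A \emph{frame} is a sequence $(x_n,\la_n)$ with $0<\la_n\le\sqrt{t_n}$. Translate $A_n$ by $x_n$ and rescale by $\la_n$. By \eqref{slice} and Uhlenbeck's compactness theorem \cite{U2}, \cite[Section 4.4]{DK}, a subsequence converges modulo gauge, smoothly outside a finite set, to a finite energy Yang-Mills connection. The convergence is smooth on any open set where the rescaled curvatures are locally bounded. The limit extends smoothly to $\R^4$ after a change of gauge \cite{U1}.

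Call a frame \emph{active} if this convergence holds and the limit is a bubble. By Lemma \ref{far}, active frames satisfy $\la_n+|x_n|=o(\sqrt{t_n})$. Call two frames \emph{orthogonal} if
$$
\frac{\la_n}{\la_n'}+\frac{\la_n'}{\la_n}+\frac{|x_n-x_n'|}{\la_n}\to\infty ,
$$
and \emph{equivalent} if this quantity is bounded.

Pairwise orthogonal active frames capture almost all the energy of their bubbles on disjoint sets. Indeed, in each frame it suffices to take a large ball and remove small balls around the singular points and around the limiting positions of the smaller frames. Such a family therefore has at most $E_0/\eps_0$ members.

We thus obtain a subsequence and pairwise orthogonal active frames $(x_n^j,\la_n^j)$, $1\le j\le J$, with limits $Q^j$, such that no further subsequence has an active frame orthogonal to all of them. Put
$$
\varrho_n(x)=\min\Big\{\sqrt{t_n},\ \min_j\big(\la_n^j+|x-x_n^j|\big)\Big\}.
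$$

\medskip\noindent{\bf Step 2: pointwise bounds.}
This step follows a familiar pattern from elliptic blow-up theory \cite{DHR}. We claim that
\begin{equation}\label{ptwise}
\limsup_{n\to\infty}\ \sup_x\varrho_n(x)^2|F_n(x)|<\infty .
\end{equation}
Otherwise there are points $y_n$ with $M_n^2:=\varrho_n(y_n)^2|F_n(y_n)|\to\infty$. Starting from $y=y_n$, move to a point $y'$ whenever $|y'-y|\le\frac18M_n|F_n(y)|^{-1/2}$ and $|F_n(y')|>4|F_n(y)|$. The total displacement is at most $\varrho_n(y_n)/4$. Since $F_n$ is continuous, the process stops at some point $y_n'$.

Let $r_n=|F_n(y_n')|^{-1/2}$. In the frame $(y_n',r_n)$ the curvature has norm $1$ at the origin and is at most $4$ on $B_{M_n/8}$. The frame is therefore active along a subsequence. Since $\varrho_n(y_n')/r_n\to\infty$, it is orthogonal to the family. This contradiction proves \eqref{ptwise}.

By \eqref{ptwise}, the convergence in any frame $(y_n,\varrho_n(y_n))$ is smooth near the origin. Maximality then gives
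\begin{equation}\label{vanish}
\varrho_n(y_n)^2|F_n(y_n)|\to0\quad\text{whenever }(y_n,\varrho_n(y_n))\text{ is orthogonal to the family.}
\end{equation}
If $J=0$, this says that $t_n\|F_n\|_{L^\infty}\to0$. Lemma \ref{far} then gives $E(A_n)\to0$, which is the required decomposition. From now on let $J\ge1$.

\medskip\noindent{\bf Step 3: the necks carry no energy.}
Fix $j$ and drop the index $n$ from the scales and centers. We may assume that all ratios among the sequences $\la^i+|x^i-x^j|$, $1\le i\le J$, and $\sqrt{t_n}$ converge in $[0,\infty]$. Discard those that are $o(\la^j)$, and choose one representative from each class of comparable sequences:
$$
\la^j=\sigma_1\ll\sigma_2\ll\dots\ll\sigma_{l_j}=\sqrt{t_n}.
$$
For large $M$ define
$$
\Omega_{j,l}(M)=\big\{|x-x^j|\le M\sigma_l,\ \ \varrho_n(x)\ge\sigma_l/M\big\},\qquad\cN_{j,l}(M)=\big\{M\sigma_l\le|x-x^j|\le\sigma_{l+1}/M\big\}.
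$$
As $j$ and $l$ vary, these sets cover $B_{\sqrt{t_n}}$. To see this for a given $x$, choose $j$ minimizing $\la^j+|x-x^j|$ and compare $|x-x^j|$ with the $\sigma_l$.

Suppose that $\sigma_l\ll|y_n-x^j|\ll\sigma_{l+1}$. Each sequence $\la^i+|x^i-x^j|$ is either $O(\sigma_l)$ or at least a constant times $\sigma_{l+1}$. Hence $\varrho_n(y_n)$ is comparable to $|y_n-x^j|$, and the frame $(y_n,\varrho_n(y_n))$ is orthogonal to the family. By \eqref{vanish} and a diagonal argument,
\begin{equation}\label{necksup}
\lim_{M\to\infty}\limsup_{n\to\infty}\ \sup_{\cN_{j,l}(M)}|x-x^j|^2|F_n|=0 .
\end{equation}
So for $M$ and $n$ large, \eqref{slice} applies at every $x\in\cN_{j,l}(M)$ with $r=|x-x^j|/8$. The cylinders belonging to different dyadic annuli have bounded overlap in space. Summing over these annuli gives
$$
\int_{\cN_{j,l}(M)}|x-x^j|^2|\tau_n|^2dx\lesssim d(t_n/2)^2\to0 .
$$
Together with \eqref{neck1} and \eqref{necksup}, this yields
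\begin{equation}\label{noneck}
\lim_{M\to\infty}\limsup_{n\to\infty}\int_{\cN_{j,l}(M)}|F_n|^2dx=0 .
\end{equation}

\medskip\noindent{\bf Step 4: conclusion.}
If the frame $(x^j,\sigma_l)$ is orthogonal to the family, then the energy in $\Omega_{j,l}(M)$ tends to zero, by \eqref{vanish}. Otherwise we may assume that it is equivalent to some $(x^i,\la^i)$. In that case $\Omega_{j,l}(M)\subset\Omega_{i,1}(M')$ for some $M'$ independent of $n$. By \eqref{noneck} and Lemma \ref{far},
$$
\lim_{M\to\infty}\limsup_{n\to\infty}\int_{\R^4\setminus\bigcup_i\Omega_{i,1}(M)}|F_n|^2dx=0 .
$$

For fixed $M$ and large $n$, the sets $\Omega_{i,1}(M)$ are disjoint, by orthogonality. In the $i$-th frame, $\varrho_n/\la^i$ converges locally uniformly, along a subsequence, to a function with a finite zero set $\Sigma_i$. The rescaled sets $\Omega_{i,1}(M)$ lie in a compact subset of $\R^4\setminus\Sigma_i$, and they exhaust $\R^4\setminus\Sigma_i$ as $M\to\infty$. By \eqref{ptwise}, the convergence to $Q^i$ is smooth on $\R^4\setminus\Sigma_i$.

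Letting $M=M_n\to\infty$ slowly, we obtain \eqref{res} and \eqref{decouple} along a subsequence of $t_n$. The bubbles are translated and rescaled copies of the $Q^i$.

For each $t$, consider the left side of \eqref{res} plus the reciprocal of the left side of \eqref{decouple}. Take its infimum over all choices of $J\le E_0/\eps_0$, $Q_j$, $\Omega_j$ and $u_j$. We have shown that this infimum tends to zero along a subsequence of every sequence $t_n\to\infty$. It therefore tends to zero as $t\to\infty$, and Theorem \ref{thm1} follows. \qed

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}\label{sec-end}

\begin{proof}[Proof of Theorem \ref{thm2}]
By the Cauchy-Schwarz inequality, for any $r_0\ge1$,
$$
\int_{r_0\le|x|\le\sqrt t}|F_0|\,|x|^{-2}dx\lesssim\|F_0\|_{L^2(|x|\ge r_0)}\sqrt{\log t}.
$$
Hence $\log\cR(t)=o(\sqrt{\log t})$. Proposition \ref{confine} gives
$$
\int_{|x|\ge M\cR(t)}|F(t)|^2\le\frac{I(t)}{M^2\cR(t)^2}+\int_{|x|\ge\rho(t)}|F(t)|^2\le\frac{C_A}{M^2}+o(1),
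$$
which is \eqref{conf}.

By Lemma \ref{reg}, a bubble of scale $\la_j$ and center $x_j$ has energy at least a universal $c>0$ in $B_{\la_j}(x_j)$. By \eqref{res} and \eqref{conf}, for a fixed large $M$ and all large $t$, at least $c/2$ of this energy lies in $B_{M\cR(t)}$. Since $|F_{Q_j}|\le\la_j^{-2}$, this forces $\la_j\lesssim M\cR(t)$. The two balls meet, so also $|x_j|\lesssim M\cR(t)$.

If $E_\infty=0$, Lemma \ref{reg} with $r^2=t/2$ gives $t\|F(t)\|_{L^\infty}\to0$. If $E_\infty>0$, then for a fixed large $M$ the ball $B_{M\cR(t)}$ eventually contains energy at least $E_\infty/2$. This gives the lower bound in (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{summable} and \eqref{intdelta}, $\int^\infty\delta\frac{ds}s<\infty$. So $R(t)$ is bounded and $\rho(t)\to\infty$. Tightness follows from \eqref{conf}.

We first show that the total flux is finite. Let $T_j=2^jt_0$ and $W(T)=\int_{t_0}^T\int w|\tau|^2$. We have
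$$
\int_{T_{j-1}}^{T_j}e\,ds\le\Phi(T_j)\quad(j\ge2),\qquad\sum_{j=2}^k\cD(T_j)\le2W(T_k).
$$
Integrating \eqref{Iprime} and using \eqref{fluxest}, we get
$$
2W(T_k)\le C_A+C_1\sum_{j=2}^k\Phi(T_j)\le C_A+W(T_k)+C_2\sup R^2\sum_{j\ge2}\delta(T_j).
$$
The last sum is finite. Hence $W(\infty)<\infty$, and \eqref{fluxest} then gives
\begin{equation}\label{finite}
\int_{t_0}^\infty e(s)\,ds<\infty,\qquad\cD(t)\to0,\qquad\Phi(t)\to0 .
\end{equation}

For $p\in\R^4$ let $I_p(t)=\int|x-p|^2\chi(|x|/\rho(t))\,|F(t)|^2dx$. As in \eqref{Iprime}, we have $I_p'\lesssim e$ once $\rho(t)\ge|p|$. Since $I_p\ge0$, \eqref{finite} shows that $I_p(t)$ converges.

Next we check that no part of $I_p$ escapes to infinity. Apply Lemma \ref{reg} on balls of radius $|x|/8$, and sum over dyadic annuli. At time $t$ this gives
$$
\int_{16R\le|x|\le\rho/8}|x|^4|\tau|^2dx\lesssim\cD(t),\qquad\rho^6\sup_{\rho/8\le|x|\le2\rho}|F|^2\lesssim\Phi(t).
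$$
Now use \eqref{neck2} with $\gamma=1$, $a=16R$ and $b=\rho/8$. For $M\ge16\sup R$ we obtain
$$
\int_{M\le|x|\le2\rho}|x|^2|F(t)|^2dx\lesssim\frac{R^4}{M^2}+\Phi(t)+\cD(t).
$$
By \eqref{finite}, every weak limit $\nu$ of $|F(t)|^2dx$ therefore satisfies
$$
\int|x-p|^2d\nu=\lim_{t\to\infty}I_p(t)\qquad\text{for all }p\in\R^4 .
$$
So all weak limits have the same barycenter and second moment. Their mass is $E_\infty$, by tightness.

Tightness also bounds $\Lambda$ from above. Suppose that $\Lambda(t_n)\to0$ along some sequence $t_n\to\infty$. A corresponding weak limit $\nu$ has mass at most $\eps_0/2$ away from one point. By the last assertion of Theorem \ref{thm1} and tightness, $\nu$ is a finite sum of atoms and absolutely continuous measures, each of mass at least $\eps_0$. Thus $\nu$ is a single atom. Every other weak limit has the same barycenter and zero variance, so it equals $\nu$. Therefore $\Lambda(t)\to0$.
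\end{proof}

\appendix

\section{The elliptic estimate on a neck}\label{app-neck}

\begin{proof}[Proof of Lemma \ref{neck}]
We first choose a gauge on $\{a\le|x|\le b\}$ in which $|x||A(x)|\lesssim V(|x|)$. This is a smoothed version of the broken gauges of \cite{U1}.

Consider the annuli $\{2^{k/4}\le|x|\le2^{(k+2)/4}\}$. On the middle sphere of each, \cite[Section 2]{U1} provides a gauge with $|x||A|\lesssim\sup|x|^2|F|$. Radial parallel transport extends this gauge to the annulus, with the same bound. On the overlap of two consecutive annuli, the transition map $u$ satisfies $|x||du|\lesssim\sup|x|^2|F|$, the supremum being taken over their union. After multiplying the gauges successively by constants, each $u$ is correspondingly close to the identity. Cutting off $\log u$ patches the gauges together and preserves the bound.

In this gauge, the equations $D_AF=0$ and $D_A^*F=\tau$ give
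$$
r^3\big\||dF|+|d{*F}|\big\|_{L^2(S^3)}\lesssim h:=g+Vy .
$$
Pass to the cylinder with coordinate $s=\log r$, and write $F^\pm=ds\wedge\beta^\pm\pm*_3\beta^\pm$, where $\beta^\pm(s)$ are one-forms on $S^3$. Then $y$ is comparable to $\|\beta^+\|+\|\beta^-\|$, and
$$
\|\pp_s\beta^\pm\mp\operatorname{curl}\beta^\pm\|+\|\operatorname{div}\beta^\pm\|\lesssim h ,
$$
with all norms in $L^2(S^3)$.

There are no harmonic one-forms on $S^3$, and the exact part of $\beta^\pm$ is $O(h)$ by the divergence bound. On coexact forms, $\operatorname{curl}$ is self-adjoint with eigenvalues $\pm2,\pm3,\dots$. Integrate the decaying modes from $r=a$ and the growing modes from $r=b$. This gives
$$
y(r)\lesssim\frac{a^2}{r^2}y(a)+\frac{r^2}{b^2}y(b)+h(r)+\int_a^b\min\Big(\frac r{r'},\frac{r'}r\Big)^2h(r')\,\frac{dr'}{r'} .
$$
Absorbing the term $V(r)y(r)$, we may write this as
$$
y\le C\frac{a^2}{r^2}y(a)+C\frac{r^2}{b^2}y(b)+z_0+\cK y,\qquad(\cK y)(r)=C\int_a^b\min\Big(\frac r{r'},\frac{r'}r\Big)^2V(r')y(r')\,\frac{dr'}{r'} .
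$$
By Young's inequality, the norm of $z_0$ in $L^2(r^{2\gamma}\frac{dr}r)$ is bounded by a constant times that of $g$, for $\gamma=0,1$.

For $\eps_1$ small, the positive operator $\cK$ has norm at most $\frac12$ on these two spaces and on $L^\infty$. This proves \eqref{neck1}. If also $\int_a^bV\frac{dr}r\le\eps_1$, then $\cK(r^{\pm2})\le\frac12r^{\pm2}$. Iterating the inequality then gives \eqref{neck2}, with $z=\sum_{n\ge0}\cK^nz_0$.
\end{proof}

\section{The parabolic estimate on three annuli}\label{app-three}

The argument is by compactness, in the manner of Simon's three annulus lemma \cite{Simon}. The two auxiliary quantities $v$ and $\varphi$ below correspond to components used in \cite[Section 4]{W1}.

\begin{proof}[Proof of Lemma \ref{three}]
Suppose that the lemma fails. After scaling to $r=1$, there are solutions $A_n$, times $t_n$, and numbers $L_n\to\infty$ and $\mu_n\to0$ which satisfy the hypotheses, but for which $m_n(1,t_n)>\mu_n/2$. We may assume that $t_n\to t_*\in[0,\infty]$.

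If $t_*<\infty$, the hypothesis on the initial data is in force for large $n$. Test the second inequality in \eqref{bochner} against a cutoff on an annulus, and use \eqref{local}. For each fixed $r$ and large $n$, this gives
\begin{equation}\label{early}
m_n(r,s)\lesssim\mu_n\big(L_n^{-1}+s/r^2\big),\qquad0\le s\le t_n .
\end{equation}
In particular $t_*>0$ in all cases.

Shift time so that $t_n$ becomes $0$. By Lemma \ref{reg}, $F_n$ and all its covariant derivatives are $O(\mu_n)$ on compact subsets of $(\R^4\setminus\{0\})\times(-t_*,0]$. Annuli are simply connected, so there are gauges in which $A_n(0)\to0$ smoothly on compact sets. By \eqref{YM}, the same convergence holds on compact sets of space-time.

Hence a subsequence of $F_n/\mu_n$ converges smoothly to a two-form $f$ with
$$
df=0,\qquad\pp_tf=\Delta f,\qquad\int_{r\le|x|\le2r}|f(s)|\,dx\le r^2 .
$$
The quadratic part of $m_n(1,t_n)$ is $O(\mu_n^2)$, so $f(0)\ne0$. If $t_*<\infty$, \eqref{early} shows that $f(s)\to0$ in $L^1_{\rm loc}(\R^4\setminus\{0\})$ as $s\downarrow-t_*$, and we extend $f$ by zero to earlier times. In both cases $f$ is closed and solves the heat equation on $(\R^4\setminus\{0\})\times(-\infty,0]$. Interior estimates give $|f|+|x||\nabla f|\lesssim|x|^{-2}$.

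We show that $f=0$. Let
$$
v_j=x_i(*f)_{ij},\qquad\varphi=x_j\pp_if_{ij}=\pp_i(x_jf_{ij}).
$$
Both solve the heat equation away from $x=0$, because $\pp_i(*f)_{ij}=0$ and $\pp_i\pp_jf_{ij}=0$. They satisfy $|v|\lesssim|x|^{-1}$ and $|\varphi|\lesssim|x|^{-2}$. Moreover $\varphi$ is the divergence of a vector field tangent to the spheres $\{|x|=r\}$, so it has mean zero on each of them.

Multiply a test function $\psi$ by a radial cutoff that vanishes on $B_\epsilon$ and equals $1$ outside $B_{2\epsilon}$. For $v$, the error caused by the cutoff is $O(\epsilon)$. For $\varphi$, the contribution of $\psi(0,t)$ vanishes because the spherical means do, and the remaining error is $O(\epsilon)$. Thus $v$ and $\varphi$ solve the heat equation on all of $\R^4\times(-\infty,0]$. Representing them by the heat kernel from time $t-T$ gives $|v|\lesssim T^{-1/2}$ and $|\varphi|\lesssim T^{-1}$ for every $T$. So both vanish.

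Since $v=0$, we have $f=dr\wedge\beta$ with $\beta$ tangent to the spheres. On each sphere, $\beta$ is closed because $df=0$ and coclosed because $\varphi=0$. Hence $\beta=0$, which contradicts $f(0)\neq0$.
\end{proof}

\end{document}
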